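# An all-genus formula for asymptotic tropical refined invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the asymptotic tropical refined invariants of every smooth projective toric surface in every genus. Their generating series is an explicit product of universal series. It is exact in codegree less than $N$, for all genera at once, when the edges of the polygon have length at least $6N$. This proves the universality predicted by Blomme and Mével and decides their quasi-modularity conjecture: it holds exactly when $g\le1$, or $g=2$ and $K^2=0$. The same identity proves the Göttsche–Shende formula for tropical refined Severi degrees, with explicit $B_1$ and $B_2$.

## 1. Introduction

Let $\Delta$ be a smooth convex lattice polygon, $X$ its toric surface and $\beta$ its curve class. Write $K=K_X$, $\chi=12-K^2$ and $g_{\max}=1+(\beta^2+K\beta)/2$. Let $BG_g(x)$ be the Block–Göttsche count of irreducible genus $g$ tropical curves of degree $\Delta$ through $g-1-K\beta$ points [BG1, IM]. As in [BM1], put
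$$\widetilde{BG}_g=x^{g_{\max}-g}(1-x)^{2g-2-K\beta}BG_g(x)\in\mathbb Z[x].$$
The *asymptotic refined invariant* $AR_g$, if it exists, is the polynomial function of $\beta$ with coefficients in $\mathbb Q[[x]]$ that agrees with $\widetilde{BG}_g$ modulo any given power of $x$ once the edges of $\Delta$ are long enough. Lengths are always lattice lengths.

Call $\Delta$ *flat* if it has horizontal top and bottom edges and all its other edges have directions $(n,\pm1)$. This is "$h$-transverse and horizontal" in [BM1]. Set
$$p(x)=\prod_{n\ge1}(1-x^n)^{-1},\qquad E_k=\sum_{n\ge1}\sigma_{k-1}(n)x^n,\qquad \dot E_k=x\,\frac{dE_k}{dx}.$$

### 1.1. Previous results

- Itenberg and Mikhalkin [IM] found the constant term $\binom{g_{\max}}{g}$.
- Brugallé and Jaramillo Puentes [BJ] proved polynomiality of the coefficients for Hirzebruch surfaces and certain weighted projective planes.
- Mével [Me] proved $AR_0=p(x)^\chi$ in the smooth $h$-transverse case.
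- Blomme and Mével [BM1] proved $AR_1=p(x)^\chi(g_{\max}-12E_2)$ for flat polygons, and computed the coefficient of $x^1$ in all genera.

Conjecture 1.1 of [BM1] says that $AR_g/p(x)^\chi-\binom{g_{\max}}g$ is a polynomial of degree at most $g$ in $\beta^2$ and $K\beta$, whose coefficients are quasi-modular forms (of mixed weight) vanishing at $x=0$. The authors also expect $AR_g$ to depend only on $\beta^2,K\beta,K^2,\chi$. In 2026 they proved an analogue for abelian surfaces [BM2].

For a fixed number of nodes, Göttsche's formula [Gö], proved by Tzeng [T], expresses Severi degrees through quasi-modular forms and two further series $B_1,B_2$. Göttsche and Shende [GS] conjectured a refined version. Göttsche and Kikwai [GK] proved multiplicativity of the refined series for $\mathbb P^2$, and a weaker statement for ruled surfaces, and checked the formula in low order. Ding and Ni [DN] proved refined polynomiality in the data of an $h$-transverse polygon.

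### 1.2. New results

We work in $\mathbb Q(z)[[x]]$. Put
$$q=xz,\qquad D=z\partial_z,\qquad \{n\}=x^{-n/2}-x^{n/2},\qquad (k)_\zeta=1+\zeta+\dots+\zeta^{k-1},$$
$$V_r(\zeta_1,\dots,\zeta_r)=\sum_{k,d\ge1}d^{r-1}\{d\}^2q^{kd}\,(k)_{\zeta_1}\cdots(k)_{\zeta_r}.$$
The coefficient of $x^0$ in $V_r$ is $D^{r-1}\frac z{1-z}$, and its other coefficients are polynomials. Let CT be the constant term in the auxiliary variables $\zeta,\eta$, taken after expanding in $x$. Define
$$P=V_1(1),\quad J(\zeta)=V_2(\zeta,\zeta^{-1}),\quad G=\exp\mathrm{CT}\log J,\quad \Theta=\prod_{n\ge1}\frac{(1-xq^n)(1-q^n/x)}{(1-q^n)^2},$$
$$\Gamma=\frac18\mathrm{CT}\frac{V_4(\zeta,\zeta^{-1},\eta,\eta^{-1})}{J(\zeta)J(\eta)}-\frac{(D\log G)^2}{8\,DP}-\frac1{12}\mathrm{CT}\frac{V_3(\zeta,\eta,\zeta^{-1}\eta^{-1})^2}{J(\zeta)J(\eta)J(\zeta\eta)},$$
$$B=\frac{\sqrt{zG}}P,\qquad \Lambda=\frac{\sqrt{z/DP}}{(1-x)\Theta}.$$
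The square roots are chosen so that $B\equiv\Lambda\equiv1 \pmod x$. Finally let $W$ be the solution, shown below to exist in $\mathbb Q(z)[[x]]$, of
$$D\log W=-\Big(\Gamma+\frac1{12}\Big)DP-\frac1{24}\Big(1-2P+\frac{D^2P}{DP}\Big),\qquad W|_{z=1}=1.\tag{1}$$
The change of variable $u=1/P$ identifies $\mathbb Q(z)[[x]]$ with $\mathbb Q(u)[[x]]$. We have $z\equiv1/(1+u)\pmod x$, and $u=0$ corresponds to $z=1$.

**Theorem A.** *Let $\Delta$ be any smooth polygon whose edges have length at least $6N$. Then, in $\mathbb Q(u)[[x]]$,*
$$\sum_{g\ge0}\widetilde{BG}_g\,u^g\equiv z^{-g_{\max}}\,B^{K\beta}\,p(q)^\chi\,W^{-K^2}\,\Lambda\pmod{x^N}.\tag{2}$$

**Theorem B.** *For every smooth projective toric surface and every $g$, the invariant $AR_g$ exists and is the coefficient of $u^g$ on the right of (2). In particular,*
$$AR_2=p(x)^\chi\Big[\binom{g_{\max}}2+(2K\beta-12g_{\max}+6)E_2+72E_2^2+6\dot E_2+K^2(\dot E_2+E_3)\Big].$$
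*The polynomiality, degree and vanishing assertions of [BM1, Conjecture 1.1] always hold. Its quasi-modularity assertion holds if and only if $g\le1$, or $g=2$ and $K^2=0$.*

**Theorem C.** *Put $\tau=P/\{1\}^2$ and $\widetilde\Delta=q\,\Theta^2p(q)^{-24}$. If the edges of the smooth polygon $\Delta$ have length at least $6(\delta+1)$, then the refined Severi degree $BG_{g_{\max}-\delta}(x)$ is the coefficient of $\tau^\delta$ in*
$$\frac{(\tau/q)^{g_{\max}-K\beta}\,B_1^{K^2}B_2^{K\beta}}{(\widetilde\Delta\,D\tau/q^2)^{1/2}},\qquad\text{where}\quad B_1=\frac1{p(q)W},\quad B_2=\sqrt{\frac G{\{1\}^2q}}.\tag{3}$$

The series $\tau$ is the $\widetilde{DG}_2$ of [GS], so (3) is the Göttsche–Shende formula. Theorem C concerns tropical counts. It does not address their conjectural equality with the invariants defined by $\chi_y$-genera. I recall that Göttsche and Mellit have announced explicit expressions for the unrefined $B_1,B_2$. I know of no written account, and claim no priority for the specialisation $x=1$.

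**Method.** We weight Mikhalkin's lattice paths by an affine function and prove that the weighted count is independent of the direction of the algorithm (§2). We evaluate it by residues (§3). Comparing directions on hexagons and rectangles determines all the series (§§4–5), and blow-ups give the general case (§6).

Operator methods for refined counts appear in [BG2], and the quantum torus in [FS]. Lemma 4 is a form of Good's inversion formula [Go], and plays the role of the long-edge graph results of [BCK, LO, GK]. The use of blow-ups was suggested in [BM1]; see also [Me].

From now on $\equiv$ means congruence modulo $x^N$, and $(s,t)$ are the coordinates of the plane.

## 2. Weighted lattice paths

Let $\lambda$ be a linear form that is injective on $\mathbb Z^2$. A $\lambda$-*path* is a sequence of lattice points of $\Delta$ along which $\lambda$ increases from its minimum to its maximum. We write a path as the word of its steps.

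The multiplicity $\mu_L$ is $1$ on the path through all lattice points of the left boundary. It is $0$ on other paths without a left turn, and on paths leaving $\Delta$. At the first left turn $(v,w)$, where $v\wedge w>0$, it satisfies
$$\mu_L(\dots v,w\dots)=\mu_L(\dots w,v\dots)+\{v\wedge w\}\,\mu_L(\dots v+w\dots).\tag{4}$$
We call these two moves a *swap* and a *merge*. Define $\mu_R$ by mirror symmetry. For an affine function $\ell$, put
$$Z_\Delta(\ell)=x^{\operatorname{Area}\Delta}\sum_\gamma\mu_L(\gamma)\mu_R(\gamma)\prod_{\xi\text{ vertex of }\gamma}\frac1{\ell(\xi)}.$$

**Lemma 1.** *If all edges have length at least $2N$, then $\sum_g\widetilde{BG}_gu^g\equiv u^{K\beta}Z_\Delta(1/u)$.*

*Proof.* We use Mikhalkin's bijection [Mi, Theorem 2 and its proof]. The nonzero terms obtained by fully expanding $\mu_L\mu_R$, over paths with $g-K\beta$ vertices, correspond to the possibly reducible genus $g$ tropical curves through a suitable generic configuration. The triangles and parallelograms swept out by merges and swaps form the dual subdivision. Including the factor $x^{\operatorname{Area}\Delta}$, a curve has weight
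$$x^{\text{area of the parallelograms}}\prod_{\text{triangles }T}(1-x^{2\operatorname{Area}T}).$$
For an irreducible curve this is its contribution to $\widetilde{BG}_g$, by Pick's formula.

A reducible curve gives a Minkowski decomposition $\Delta=\Delta_1+\Delta_2$, and its parallelograms have total area at least the mixed area of the summands. This is at least $|v_1\wedge v_2|$ for any segments $v_i\subset\Delta_i$. Take two nonparallel edges of $\Delta$. Each gives a segment of length at least $N$ in one summand. If these lie in different summands, the mixed area is at least $N^2$. Otherwise, a lattice segment of the other summand is transverse to one of them, and the mixed area is at least $N$. ∎

**Proposition 2.** *$Z_\Delta(\ell)$ is independent of $\lambda$.*

*Proof.* As $\lambda$ rotates, the sum can change only at finitely many rational directions. Using $SL_2(\mathbb Z)$, it suffices to compare $\lambda_\pm=t\pm\varepsilon_0s$ for small irrational $\varepsilon_0>0$. A $\lambda_+$-path has upward and rightward steps, and a $\lambda_-$-path has upward and leftward steps. Assume that the minimum of $t$ on $\Delta$ is $0$. Treat the coefficients of $\ell$ as indeterminates, and put $\epsilon=\partial\ell/\partial s$.

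*Step 1: multiplicities as linear forms.* Let $U_L$ and $U_R$ be the algebras generated by $e_v$ and $f_v$ respectively, for $v\ne0$ with $v_2\ge0$, subject to
$$[e_v,e_w]=\{v\wedge w\}e_{v+w},\qquad [f_v,f_w]=-\{v\wedge w\}f_{v+w}.$$
These are commutator brackets of a quantum torus, so the Poincaré–Birkhoff–Witt theorem applies. Order the generators clockwise from $(-1,0)$ in $U_L$, and counterclockwise from $(1,0)$ in $U_R$.

For $i\in\mathbb Z$ define a linear form $\phi^L_i$ on $U_L$ as follows. Read an ordered monomial as a path from $(i,0)$. It has value $1$ if it goes left by unit steps to the bottom left corner of $\Delta$, climbs the left side by primitive steps, and then takes any number of unit steps to the right. Other ordered monomials have value $0$. Define $\phi_i^R$ by mirror symmetry. Writing $e_k=e_{(k,0)}$ and $f_k=f_{(k,0)}$, we have for $k>0$
$$\begin{aligned}\phi^L_i(e_{-k}w)&=\delta_{k1}\phi^L_{i-1}(w),&\phi^R_i(f_kw)&=\delta_{k1}\phi^R_{i+1}(w),\\ \phi^L_i(we_k)&=\delta_{k1}\phi^L_i(w),&\phi^R_i(wf_{-k})&=\delta_{k1}\phi^R_i(w).\end{aligned}\tag{5}$$

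Moreover, $\phi^L_i$ vanishes on any word whose path leaves $\Delta+\mathbb R_{\ge0}(1,0)$. To see this, take an affine function that vanishes on a left edge and is positive to its right. The vertex between two steps in the wrong order is never a strict local minimum of this function. So reordering cannot increase its minimum along the path. The mirror statement holds for $\phi_i^R$. We call this the *support property*.

The recursion (4) is exactly the reordering algorithm. Hence, for a path from $(i,0)$ without leftward horizontal steps, $\phi_i^L\phi_i^R$ equals $\mu_L\mu_R$ if the path is a $\lambda_+$-path, and vanishes otherwise. The analogous statement holds for $\lambda_-$.

*Step 2: an interpolation.* Consider the free right $U_L\otimes U_R$-module on symbols $[i,j]$. Put $\phi([i,j]\,w\otimes w')=\phi_i^L(w)\phi_j^R(w')$. Let $\mathsf L$, also acting on the right, multiply $[i,j]\,w\otimes w'$ by the value of $\ell$ at the end of the path $w$ from $(i,0)$. Put $\Sigma=\sum_i[i,i]$ and
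$$\Omega_\vartheta=\sum_{v_2>0}e_vf_v+(1-\vartheta)\sum_{k>0}e_kf_k+\vartheta\sum_{k>0}e_{-k}f_{-k},\qquad \varphi_n(\vartheta)=\phi\big(\Sigma(\Omega_\vartheta-\mathsf L)^n\big).$$
By the support property, all sums here and below become finite after applying $\phi$. Expanding $(T+\mathsf L-\Omega_\vartheta)^{-1}$ in two ways shows that $\sum_nT^{-n-1}\varphi_n(\vartheta)$ equals $Z_\Delta(\ell+T)$, computed with $\lambda_+$ for $\vartheta=0$ and with $\lambda_-$ for $\vartheta=1$.

*Step 3: $\varphi_n$ is constant.* For $k\ne0$ let $c_k=e_k-f_{-k}$. The commutators of $e_k$ and of $f_{-k}$ with $\Omega_\vartheta$ both equal $\sum_{v_2>0}\{kv_2\}e_{v+(k,0)}f_v$. So $c_k$ commutes with $\Omega_\vartheta$. For $k>0$ it follows that
$$[\Omega_\vartheta-\mathsf L,\;c_{-k}c_k]=k\epsilon\,(e_{-k}f_{-k}-e_kf_k).$$
Therefore
$$\frac{d\varphi_n}{d\vartheta}=\sum_{k>0}\frac1{k\epsilon}\,\phi\Big(\Sigma\,\big[(\Omega_\vartheta-\mathsf L)^n,\;c_{-k}c_k\big]\Big).$$
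By the second line of (5), $\phi$ kills any expression ending in $c_k$. By the first line, an initial $\Sigma c_{-k}$ may be replaced by $\delta_{k1}\sum_i([i-1,i]-[i,i+1])=0$. This replacement preserves endpoints, so it is compatible with $\mathsf L$. Thus the derivative vanishes. ∎

## 3. Floors and residues

Use $\lambda_+$. Suppose a path visits the heights $t_0<\dots<t_a$, which we call *rows* $0,\dots,a$. Its $i$-th upward step, or *floor*, has height $n_i=t_i-t_{i-1}$.

In $U_L$ move all horizontal steps to the end of the word, and in $U_R$ move them to the beginning, using
$$e_de_v=e_ve_d+\{dv_2\}e_{v+(d,0)},\qquad f_vf_d=f_df_v+\{dv_2\}f_{v+(d,0)}.$$
In each resulting term, a horizontal step of length $d$ in row $m$ acquires an interval $[i,j]\ni m$: it is absorbed by floor $i$ in $U_R$ and by floor $j+1$ in $U_L$. We put $i=0$, respectively $j=a$, if it is not absorbed. By (5), this forces $d=1$.

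There remain two paths $l,r$ of upward steps, joining the two left corners and the two right corners of $\Delta$. Let $\omega_m$ be their horizontal distance in row $m$. Adding up horizontal displacements gives two facts.

- **(a)** The steps whose interval contains $m$ have total length $\omega_m$.
- **(b)** A vertex of the original path in row $m$ lies to the right of $l$ by the total length of the earlier horizontal steps with $j\ge m$.

Conversely, take $l,r$ visiting the same heights and, for each row, an ordered list of steps with intervals satisfying (a). These data determine the original path by (b).

Let $\nu(l)\in\mathbb Z[x]$ be $\phi^L(l)$ times $x$ to the area between $l$ and the left side. Define $\nu(r)$ likewise. By (a), the area between $l$ and $r$ is the sum over horizontal steps of $d\big(t_j-t_i+\frac{n_i+n_{j+1}}2\big)$, where $n_0=n_{a+1}=0$. So each horizontal step has weight
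$$w_{ij}(d)=x^{d(t_j-t_i)}(1-x^{dn_i})(1-x^{dn_{j+1}}),$$
where the first bracket is replaced by $\delta_{d1}$ if $i=0$, and the second if $j=a$. Put
$$S=\sum_{0\le i\le j\le a}\ \sum_{d\ge1}\frac{w_{ij}(d)}d\,(z_i\cdots z_j)^d,\qquad z_m=e^{y_m}.$$
Write $S_m,S_{mn},\dots$ for the derivatives of $S$ in the variables $y$. Summing over the ordered lists in each row proves the following.

**Proposition 3.** *If $\ell$ has the constant value $P_m$ on row $m$, then*
$$Z_\Delta(\ell)=\sum_{l,r}\nu(l)\nu(r)\,\big[z_0^{\omega_0}\cdots z_a^{\omega_a}\big]\prod_{m=0}^a\frac1{P_m-S_m}.$$

Modulo $x$, we have $S_m=z_m/(1-z_m)$ for $0<m<a$, and $S_m=z_m$ for $m=0,a$. So for any set $I$ of rows, the equations $S_m=P_m$ $(m\in I)$ have a unique solution $(z_m)_{m\in I}$ in power series in $x$. The other $z_n$ and the $P_m$ are treated as independent parameters. Let $H=(S_{mn})_{m,n\in I}$ be evaluated at this solution, and put $A=H^{-1}$. Thus $A_{mn}=\partial y_m/\partial P_n$, and $A$ is symmetric.

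**Lemma 4.** *If $\omega_m\ge N$ for all $m\in I$, then*
$$\Big[\prod_{m\in I}z_m^{\omega_m}\Big]\prod_m\frac1{P_m-S_m}\equiv\frac{\prod_{m\in I}z_m^{-\omega_m}}{\det H}\prod_{n\notin I}\frac1{P_n-S_n},$$
*where the right side is evaluated at the solution.*

*Proof.* For $k\ge1$, the coefficient of $x^k$ in $S$ is a polynomial of degree at most $k$ in each variable. So for $k<N$, the coefficient of $x^k$ in $\prod(P_m-S_m)^{-1}$ is a finite sum of products of rational functions of one variable. The function of $z_m$ is $O(z_m^k)$ at infinity. Its only finite pole is $z_m^0$, the solution modulo $x$.

After division by $z_m^{\omega_m+1}$ there is no residue at infinity. So the residue at $0$ is minus the residue at $z_m^0$. Now truncate $S$ modulo $x^N$, give the parameters generic complex values, and take $x$ small. The left side is congruent to the integral, over a small torus around $z^0$, of
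$$\prod_{n\notin I}\frac1{P_n-S_n}\prod_{m\in I}\frac{z_m^{-\omega_m}\,dy_m}{2\pi\sqrt{-1}\,(S_m-P_m)}.$$
The $S_m$ with $m\in I$ are local coordinates there, with Jacobian $\det H$. Cauchy's formula gives the result. ∎

The matrix $H^0=H|_{x=0}$ is diagonal. Hence $\det H=\prod_m\rho_m$, where
$$\rho_m=H^0_{mm}\exp\big(\log((H^0)^{-1}H)\big)_{mm}.$$

**Lemma 5 (locality).** *At the solution, the coefficient of $x^k$ in $z_m$, $S_m$, $\rho_m$ or $A_{mn}$ depends only on the rows within distance $k$ of $m$, with their parameters and adjacent floors. Also $A_{mn}=O(x^{|m-n|})$.*

*Proof.* Modulo $x$ the equations decouple. Solve them by iteration, and expand the inverse and the logarithm. Each term is built from summands of $S$ whose intervals form an overlapping cluster containing $m$, and also $n$ in the case of $A_{mn}$. Since $x^{j-i}$ divides $w_{ij}$, a cluster of diameter $k$ carries a factor $x^k$. ∎

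## 4. Flat polygons

Let $\Delta$ be smooth and flat, with edges of length at least $2N$. Let $a$ be its height and $b,\bar b$ the lengths of its bottom and top edges.

A step of height greater than one contributes zero. So all $n_i$ equal $1$, and $l,r$ are permutations of the primitive steps of the two sides. Each $\nu$ is a power of $x$, whose exponent is the sum of $|v\wedge w|$ over inverted pairs of steps.

When this exponent is less than $N$, only steps within distance $N$ of a common corner can be inverted. As in [Me, BM1], the permutation then cuts a Young diagram $Y$ off each of the $\chi-4$ side corners. For a corner in row $m$, a box of content $k$ lowers $\omega_{m+k}$ by one. All widths remain at least $N$, so Lemma 4 applies to all rows. With $\omega_m$ now denoting the width of $\Delta$, we obtain
$$Z_\Delta(\ell)\equiv\prod_{m=0}^az_m^{-\omega_m}\rho_m^{-1}\prod_{\text{side corners }v}\ \sum_Y\prod_{\square\in Y}xz_{m(v)+\mathrm{content}(\square)}.\tag{6}$$

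### 4.1. The product formula

Take all $P_m=P$. By Lemma 5 the equations also make sense for the chains of rows $\mathbb Z$ and $\mathbb Z_{\ge0}$.

For the chain $\mathbb Z$, the solution is $z_m=z$. If $\zeta_1\cdots\zeta_r=1$, then at this solution
$$\sum_{m_2,\dots,m_r}S_{m_1\dots m_r}\,\zeta_1^{m_1}\cdots\zeta_r^{m_r}=V_r(\zeta_1,\dots,\zeta_r).\tag{7}$$
So $H$ and $A$ are Toeplitz matrices with symbols $J$ and $1/J$, and $\rho_m=G$.

For the chain $\mathbb Z_{\ge0}$, define the $x$-adically convergent products
$$C=\prod_{m\ge0}\frac{z_m}z,\qquad W=\prod_{m\ge1}\Big(\frac z{z_m}\Big)^m,\qquad F=\rho_0\prod_{m\ge1}\frac{\rho_m}G.$$
We prove in §5 that this $W$ satisfies (1).

We first check regularity at $u=0$. For $m\ge1$ write $S_m=\frac{z_m}{1-z_m}+g_m$, where $g_m=O(x)$ has degree at most one in $z_0$. The equations read
$$(1-x)\,uz_0\sum_{j\ge0}x^jz_1\cdots z_j=1,\qquad z_m=\frac{1-ug_m}{1+u-ug_m}.$$
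By iteration, $uz_0$ and the $z_m$ with $m\ge1$ lie in $\mathbb Z[u,(1+u)^{-1}][[x]]$, and these $z_m$ equal $1$ at $u=0$. Hence $W$ is regular at $u=0$ with value $1$. The same holds for $z$, and then for $B$ and $\Lambda$ by their definitions.

Near the ends of $\Delta$ we have $\omega_m=b+\delta m$ and $\omega_{a-m}=\bar b+\bar\delta m$. Each side corner lowers the slope of $\omega$ by one, so $\delta+\bar\delta=\chi-4$. By (6) and Lemma 5,
$$Z_\Delta(P)\equiv z^{-\sum\omega_m}\,C^{-b-\bar b}\,G^{1-a}F^{-2}\,(p(q)W)^{\chi-4}.$$
For a rectangle this is $z^{-ab}(zC^2)^{-b}G^{1-a}F^{-2}$. It must be symmetric in $a$ and $b$, so
$$zC^2=G,\qquad\text{that is,}\quad uzC=B.\tag{8}$$
Now $-K\beta=2a+b+\bar b$ and $\sum\omega_m=g_{\max}+a-1+b+\bar b$. Lemma 1 gives
$$\sum_g\widetilde{BG}_gu^g\equiv z^{-g_{\max}}B^{K\beta}(p(q)W)^{\chi-4}\cdot\frac{zG}{F^2}.\tag{9}$$

### 4.2. The last factor

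Below, a prime denotes $d/dP$ at fixed $x$, with all $P_m$ moving together. Put $y=\log z$, so that $y'=1/DP$. Put
$$\kappa=\sum_{r>0}r^2\,[\zeta^r]\frac1{J(\zeta)}.$$

**Lemma 6.** $\ 6\kappa\,DP=\frac12\big(1+2P-D^2P/DP\big)=D\log\Lambda.$

*Proof.* Let $\widehat P=\sum k^3\{d\}^2q^{kd}$. We first recall the proof of the known identities
$$D\Theta=-P\,\Theta,\qquad D^2\Theta=-\widehat P\,\Theta.$$
Write $x=e^v$. The odd Jacobi theta function is $\theta(v)=2\theta_v(0)\sinh(v/2)\,\Theta$. It satisfies $\theta_{vv}=2D\theta$ and Kronecker's identity [Z, §3]
$$\frac{\theta_v(0)\theta(v+w)}{\theta(v)\theta(w)}=\frac12\Big(\coth\frac v2+\coth\frac w2\Big)-2\sum_{k,d\ge1}\sinh(dv+kw)\,q^{kd}.$$
Take the odd part in $w$ and subtract its limit at $v=0$. By the heat equation, the left side becomes $wD\Theta/\Theta+\frac{w^3}6D^2\Theta/\Theta+O(w^5)$. The right side becomes $-wP-\frac{w^3}6\widehat P+O(w^5)$. This proves both identities, and hence $\widehat P=DP-P^2$.

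Now $J(e^w)=DP+\frac{w^2}{12}D(\widehat P-P)+O(w^4)$, and $\kappa$ is the coefficient of $w^2$ in $1/J(e^w)$. This gives the first equality. The second follows from $D\log\Theta=-P$. ∎

**Proposition 7.** $\ zG/F^2=p(q)^4W^{-8}\Lambda.$

*Proof.* Let $t_1,t_2$ be lattice coordinates and $t_3=-t_1-t_2$. Choose a hexagon
$$\Delta=\{\alpha_i\le t_i\le\bar\alpha_i,\ i=1,2,3\}$$
with edges of length at least $2N$ and with $T=\sum_i(\alpha_i+\bar\alpha_i)\ne0$. It is flat for each of the three height functions $t_i$, with $\delta=\bar\delta=1$.

Put $\partial=\partial_\epsilon|_{\epsilon=0}$ and $M(t)=\partial\log Z_\Delta(P+\epsilon t)$. This is linear in $t$, so $\sum_iM(t_i)=0$. By Proposition 2, we may compute each $M(t_i)$ from (6), using the rows of $t_i$. Drop the index $i$, so that $P_m=P+\epsilon(\alpha+m)$.

Far from the ends, the reflection symmetry of the chain $\mathbb Z$ about $m$ gives
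$$\partial y_m=(\alpha+m)y',\qquad\partial\log\rho_m=(\alpha+m)(\log G)'.$$
Near the bottom, $\partial y_m=(\alpha+m)y_m'+\sum_n(n-m)A_{mn}$. By the symmetry of $A$, for large $m_0$,
$$\sum_{m\le m_0}\sum_n(n-m)A_{mn}=\sum_{m\le m_0<n}(n-m)A_{mn}\equiv\kappa.$$
So on the chain $\mathbb Z_{\ge0}$,
$$\begin{aligned}\sum_{m\ge0}\big(\partial y_m-(\alpha+m)y'\big)&=\alpha(\log C)'+\kappa-(\log W)',\\ \sum_{m\ge0}m\big(\partial y_m-(\alpha+m)y'\big)&=-\alpha(\log W)'+k_1,\\ \partial\log\rho_0+\sum_{m\ge1}\big(\partial\log\rho_m-(\alpha+m)(\log G)'\big)&=\alpha(\log F)'+k_2,\end{aligned}$$
where $k_1,k_2$ are independent of $\alpha$. At the top the same formulas hold with $\bar\alpha$ in place of $\alpha$, and with the signs of the terms not involving $\alpha$ reversed. Since $\delta=\bar\delta$, the terms $k_1,k_2$ cancel in $M(t)$.

Transposing a Young diagram negates its contents. So the two side corners contribute $c\,(\log p(q))'$, where $c$ is the sum of their heights.

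The trapezoid rule and the lattice measure on $\partial\Delta$ give
$$\sum_m(\alpha+m)\omega_m=\int_\Delta t+\frac{b\alpha+\bar b\bar\alpha}2+\frac{\bar b-b}6,\qquad\int_{\partial\Delta}t=b\alpha+\bar b\bar\alpha+a(\alpha+\bar\alpha).$$
Collecting terms and using (8), we find
$$\begin{aligned}M(t)\equiv{}&-y'\int_\Delta t-\frac{(\log G)'}2\int_{\partial\Delta}t+(\alpha+\bar\alpha)\Big(\log\frac{W\sqrt G}F\Big)'\\&+(\bar b-b)\Big(\kappa-(\log W)'-\frac{y'}6\Big)+c\,(\log p(q))'.\end{aligned}$$

Sum over the three directions. The integrals cancel. The side corners for $t_1$ have heights $-\alpha_2-\bar\alpha_3$ and $-\bar\alpha_2-\alpha_3$, so the three values of $c$ add up to $-2T$. Also $\bar b-b=c-\alpha-\bar\alpha$, so these differences add up to $-3T$. Divide by $T$ and let $N\to\infty$. The result is
$$\Big(\log\frac{zGW^8}{F^2p(q)^4}\Big)'=6\kappa=(\log\Lambda)'.$$
This proves the proposition up to a factor in $\mathbb Q[[x]]$. Setting $u=0$ in (9) and using $AR_0=p(x)^\chi$ [Me] shows that the factor is $1$. ∎

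Together with (9), this proves (2) for flat polygons with edges of length at least $2N$, with $W$ defined by its product.

## 5. The formula for $W$

We need an identity about stationary phase. Let $S(y)$ be any function of $n$ variables with invertible Hessian $H=A^{-1}$. Define $y(\mathbf P)$ by $\nabla S=\mathbf P$. The standard expansion of $\int e^{(S-\mathbf P\cdot y)/\epsilon}dy$, without its Gaussian normalising constant, is
$$\Psi(\mathbf P,\epsilon)=\exp\Big(\frac{S-\mathbf P\cdot y}\epsilon-\frac12\log\det H+\epsilon\,\Gamma_S+O(\epsilon^2)\Big)\Big|_{y=y(\mathbf P)},$$
where, summing over all indices,
$$\Gamma_S=\tfrac18S_{ijkl}A_{ij}A_{kl}-\tfrac18S_{ijk}S_{lmr}A_{ij}A_{kl}A_{mr}-\tfrac1{12}S_{ijk}S_{lmr}A_{il}A_{jm}A_{kr}.$$
For multi-indices $\alpha$, define $Q_\alpha(y,\epsilon)$ by
$$\exp\frac{S(y)-S(y-\epsilon\sigma)}\epsilon=e^{\sigma\cdot\nabla S(y)}\sum_\alpha Q_\alpha\,\sigma^\alpha.$$
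Each power of $\epsilon$ involves only finitely many $\alpha$.

**Lemma 8.** *With $\mathbf 1=(1,\dots,1)$, as power series in $\epsilon$,*
$$\sum_\alpha(-\partial_{\mathbf P})^\alpha\Big(\frac{Q_\alpha\,e^{-b\mathbf 1\cdot y}}{\det H}\Big|_{y=y(\mathbf P)}\Big)=\Psi(\mathbf P+\epsilon b\mathbf 1,\epsilon)\,\Psi(\mathbf P,-\epsilon).\tag{10}$$

*Proof.* Divide by $e^{-b\mathbf 1\cdot y}/\det H$. Each coefficient on either side becomes a universal polynomial in $b$, the $A_{ij}$ and the derivatives of $S$. So we may assume that $S$ is real and strictly convex near the point considered, that $b$ is imaginary, and that $\epsilon=-\sqrt{-1}\,\hbar$ with $\hbar\to0^+$.

Let $\psi$ be a cutoff function with small support, equal to $1$ near that point. Consider
$$(2\pi\hbar)^{-n}\iint\psi(y)\psi(\tilde y)\,e^{(S(y)-(\mathbf P+\epsilon b\mathbf 1)\cdot y)/\epsilon}\,e^{-(S(\tilde y)-\mathbf P\cdot\tilde y)/\epsilon}\,dy\,d\tilde y.$$
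Stationary phase in each factor gives the right side of (10), locally uniformly in $\mathbf P$.

Alternatively, substitute $\tilde y=y-\epsilon\sigma$ with $\sigma$ imaginary, and use $\xi=\nabla S(y)$ as a coordinate. This gives a Fourier integral with kernel $(2\pi)^{-n}e^{\sigma\cdot(\xi-\mathbf P)}$. Pair it with a test function of $\mathbf P$. The integrand then decays rapidly in $\sigma$, so we may Taylor expand in $\hbar$ under the integral. Fourier inversion gives the left side of (10). The two asymptotic expansions must agree. ∎

Now take $\Delta=[0,b]\times[0,a]$ and $\ell=P+\epsilon(s-b/2)$. Let $\Upsilon(a,b)$ be the coefficient of $\epsilon^2$ in $\log Z_\Delta(\ell)$. Fix $a\ge2N$. We compute $\Upsilon(a+1,b)-\Upsilon(a,b)$ modulo $x^N$ in two ways, which agree by Proposition 2. Each is a polynomial in $b$ for large $b$, and we compare the coefficients of $b^1$.

**Vertical rows.** Here the rows are $m=0,\dots,b$, with $P_m=P+\epsilon(m-b/2)$. By (6), $\log Z\equiv-a\sum y_m-\log\det H$. Since $A$ is symmetric, $\sum_k\partial_{P_m}\partial_{P_n}y_k=A_{mn}'$. So the difference is $-\frac12R'$, where
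$$R=\sum_{m,n}\Big(m-\frac b2\Big)\Big(n-\frac b2\Big)A_{mn}=\sum_m\Big(m-\frac b2\Big)^2y_m'-\frac12\sum_{m,n}(m-n)^2A_{mn}.$$
Apply Lemma 5. The first term on the right has bulk part $y'\,b(b+1)(b+2)/12$, and each end adds $\sum_{m\ge0}(m-b/2)^2(y_m'-y')$. The second term is $-\kappa b$ plus a constant. Hence the coefficient of $b$ in the difference is
$$-\Big(\frac{y'}{12}+(\log W)'-\frac\kappa2\Big)'.\tag{11}$$

**Horizontal rows.** Put $P_*=P-\epsilon b/2$. Write $1/\ell(\xi)=\int_0^\infty e^{-T\ell(\xi)}dT$, and regard $T$ as time spent at the vertex $\xi$. Let $\sigma_m$ be the total time spent in row $m$.

By fact (b) of §3, a horizontal step of length $d$ with interval $[i,j]$ contributes a factor $e^{-\epsilon dT}$, where $T$ is now the time remaining until the path leaves row $j$. Integrating over the moment of the step gives
$$\frac{1-e^{-\epsilon d(\sigma_i+\dots+\sigma_j)}}{\epsilon d}.$$
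The steps are ordered by their times, so the sum over all collections of steps is an exponential:
$$Z_\Delta(\ell)=[z_0^b\cdots z_a^b]\int_{\mathbb R_+^{a+1}}e^{-P_*\mathbf 1\cdot\sigma}\exp\frac{S(y)-S(y-\epsilon\sigma)}\epsilon\,d\sigma.$$
The integral equals $\sum_\alpha Q_\alpha(-\partial_{\mathbf P})^\alpha\prod_m(P_m-S_m)^{-1}$ at $\mathbf P=P_*\mathbf 1$.

At $z_m=1$, the function $Q_\alpha$ has a pole of order at most $\alpha_m$, which is cancelled by $(P_m-S_m)^{-\alpha_m-1}$. So for large $b$ the proof of Lemma 4 applies modulo $(x^N,\epsilon^3)$, and the derivatives $\partial_{\mathbf P}$ can be taken outside the contour integral. This gives the left side of (10). Therefore
$$Z_\Delta(\ell)\equiv\Psi\big((P+\epsilon b/2)\mathbf 1,\epsilon\big)\,\Psi\big((P-\epsilon b/2)\mathbf 1,-\epsilon\big)\pmod{x^N,\epsilon^3}.$$
The coefficient of $\epsilon^2b$ in the logarithm is $\Gamma_S'$.

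The cluster argument of Lemma 5 also applies to $\Gamma_S$. So increasing $a$ by one increases $\Gamma_S$ by its value per row on the chain $\mathbb Z$. By (7), this value is $\Gamma$. For the middle term, we use $\sum_{i,j}S_{ijk}A_{ij}=\mathrm{CT}(DJ/J)=D\log G$ and $\sum_lA_{kl}=1/DP$. Hence the coefficient of $b$ in the difference is $\Gamma'$.

**Conclusion.** Comparing with (11), the series
$$\Gamma+\frac{y'}{12}+(\log W)'-\frac\kappa2$$
is independent of $P$. Evaluate it at $z=1$, coefficient by coefficient in $x$. The last three terms vanish there. Since $(1-z)^rV_r\to(r-1)!$, the first tends to $\frac68-\frac48-\frac4{12}=-\frac1{12}$. Multiplying by $DP$ and using Lemma 6 gives (1).

## 6. All smooth polygons

**Lemma 9.** *Let $b\ge2N$. Suppose that the smooth polygon $\Delta$ has edges of length at least $2N$, and coincides with the cone $\{0\le s\le t\}$ for $t\le b+4N$. Put $\Delta_b=\Delta\cap\{t\ge b\}$. Then (2) holds for $\Delta$ if and only if it holds for $\Delta_b$.*

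*Proof.* Apply Proposition 3 to both polygons. If $\nu(l)\not\equiv0$, then $l$ can be turned into the left side by merges and fewer than $N$ swaps. A step of height one cannot result from merging upward steps. So the primitive steps of the lowest left edge already occur in $l$, and any other step of $l$ precedes fewer than $N$ of them.

Hence $l$ follows the left side up to height $b+3N$, and likewise $r$ follows the right side. The relevant pairs $(l,r)$ for $\Delta$ and $\Delta_b$ therefore correspond to each other, with the same weights $\nu$.

Fix such a pair, and label the lower rows by their heights. Apply Lemma 4 with $I=\{b+1,\dots,b+2N\}$, where $\omega_m=m$. The result is a product with one factor per row: $z_m^{-m}\rho_m^{-1}$ for $m\in I$, and $(P-S_m)^{-1}$ otherwise. By Lemma 5, modulo $x^N$:

- the factors with $m\le b+N$ involve only variables below $I$, and do not depend on $(l,r)$ or on the upper part of $\Delta$;
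- the other factors involve only variables above $I$, and are the same for $\Delta$ and $\Delta_b$.

Extracting the remaining coefficients and summing over $(l,r)$ gives
$$Z_\Delta(P)\equiv\mathcal L\,\mathcal U(\Delta),\qquad Z_{\Delta_b}(P)\equiv\mathcal L_*\,\mathcal U(\Delta),$$
where $\mathcal L,\mathcal L_*$ depend only on $b$ and $N$.

First take $\Delta$ lattice equivalent to a large square. Both polygons are then flat in suitable coordinates, so they satisfy (2). Thus $\mathcal L$ and $\mathcal L_*$ are units, and their ratio is the one predicted by (2) and Lemma 1. Passing from $\Delta$ to $\Delta_b$ changes $g_{\max},K\beta,\chi,K^2$ by amounts that depend only on $b$. So the predicted ratio is the same for every $\Delta$. ∎

*Proof of Theorem A.* A smooth quadrilateral is flat in suitable coordinates. A smooth triangle of size at least $6N$ reduces to a flat quadrilateral by Lemma 9 with $b=2N$.

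By the classification of smooth toric surfaces, a smooth polygon with at least five edges has an edge whose divisor is a $(-1)$-curve. It therefore has the form $\Delta_b$, where $\Delta$ is smooth with one edge fewer and all edges of length at least $6N$. Conclude by induction and Lemma 9. ∎

## 7. Proofs of Theorems B and C

*Proof of Theorem B.* The series $z,B,W,\Lambda$ and $p(q)/p(x)$ are regular at $u=0$ with value $1$. So the coefficient of $u^g$ on the right of (2) is $p(x)^\chi$ times a polynomial of degree at most $g$ in $g_{\max}$ and $K\beta$. Modulo $x$ the right side is $(1+u)^{g_{\max}}$. This proves existence and the polynomiality, degree and vanishing assertions.

Put $z=e^{-h}$, so that $D=-\partial_h$. Let $\mathring V_r=V_r-D^{r-1}\frac z{1-z}$. Shifting the summation index $k$ shows that its constant term on $\zeta_1\cdots\zeta_r=1$ is
$$\sum_{k,d\ge1}d^{r-1}\big(k(2\cosh hd-2)-2\sinh hd\big)q^{kd}.$$
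For $r=1,2,3$ this is respectively
$$-2hE_2+3h^2\dot E_2+O(h^3),\qquad-2hE_3+O(h^2),\qquad O(h).$$
Consequently
$$G=\frac z{(1-z)^2}\big(1-2h^3E_3+O(h^4)\big),\qquad DP=\frac z{(1-z)^2}\big(1+2h^2E_2-6h^3\dot E_2+O(h^4)\big),$$
and $1-2P+D^2P/DP=2+O(h^2)$. Up to $O(h^4)$, the three terms of $\Gamma$ exceed their values at $x=0$ by
$$3h^3E_3,\qquad h^2E_2-3h^3(\dot E_2+E_3),\qquad-2h^3E_3.$$
At $x=0$ we have $(\Gamma+\frac1{12})DP=-\frac1{12}$. So (1) and Lemma 6 give
$$\log W=hE_2-h^2\big(E_3+\tfrac32\dot E_2\big)+O(h^3),\qquad\log\Lambda=O(h^3).$$
Also $\log\big(p(q)/p(x)\big)=-hE_2+\frac12h^2\dot E_2+O(h^3)$. Solving $uP=1$ for $h$, we obtain
$$\sum_gAR_gu^g=p(x)^\chi\exp\big(g_{\max}\,h+K\beta\,\log B+c(u)\big),\tag{12}$$
where $c(u)$ is independent of $\beta$, and
$$\begin{aligned}h&=\log(1+u)-2E_2u^3+O(u^4),\\ \log B&=2E_2u^2-(E_2+3\dot E_2+E_3)u^3+O(u^4),\\ c(u)&=-12E_2u+\big(6E_2+6\dot E_2+K^2(\dot E_2+E_3)\big)u^2+O(u^3).\end{aligned}$$
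This gives the formula for $AR_2$, and quasi-modularity in the stated cases.

The series $E_3$ is not quasi-modular. Indeed, put $x=e^{-t}$ with $t\to0^+$. By its transformation law, a quasi-modular form is a polynomial in $1/t$ up to an exponentially small error. But the Mellin transform of $E_3(e^{-t})$ is Euler's gamma function times $\zeta(s)\zeta(s-2)$, where $\zeta$ is Riemann's function. This has a pole at every negative odd integer, so the asymptotic expansion of $E_3$ does not terminate.

Now expand (12), noting that $g_{\max}$ has degree $2$ in $\beta$ and $K\beta$ has degree $1$. For $g\ge2$, discard the terms with quasi-modular coefficients and those of degree at most $2g-6$ in $\beta$. What remains of $AR_g/p(x)^\chi$ is
$$E_3\Big(K^2\frac{g_{\max}^{\,g-2}}{(g-2)!}-K\beta\,\frac{g_{\max}^{\,g-3}}{(g-3)!}\Big),$$
with the second term absent for $g=2$. If $K^2\ne0$, the homogeneous part of degree $2g-4$ is therefore not quasi-modular. If $K^2=0$ and $g\ge3$, the part of degree $2g-5$ is not. ∎

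*Proof of Theorem C.* Write $N^\delta=BG_{g_{\max}-\delta}$. By definition,
$$\sum_g\widetilde{BG}_gu^g=u^{g_{\max}}(1-x)^{\beta^2}\sum_\delta N^\delta\tau^\delta.$$
We also have
$$\frac1{uz}=(1-x)^2\,\frac\tau q,\qquad B=\frac{B_2}{(1-x)\,\tau/q},\qquad\Lambda=\frac1{(1-x)^2\,\Theta\sqrt{D\tau/q}}.$$
So (2) says that $\sum_\delta N^\delta\tau^\delta$ is congruent to (3) modulo $x^N$.

Expand at $z=0$. Let $\mathcal A\subset\mathbb Q[[z,x]]$ be the ring of series in $q$ whose $q^n$-coefficient is a symmetric Laurent polynomial in $x$ of degree at most $n$. Each $V_r/(\{1\}^2q)$ has this form, with coefficients polynomial in the $\zeta_i$, and has constant term $1$. Hence $\tau/q$, $D\tau/q$ and $B_2$ lie in $\mathcal A$ with constant term $1$, as do $\Theta$ and $p(q)$.

Likewise the right side of (1) lies in $\mathcal A$, with constant term $\frac1{12}-\frac1{12}=0$. The congruence for $\mathbb P^2$ at $z=0$, where $N^0=1$, gives $W|_{z=0}=1$. So $W\in\mathcal A$, and (3) lies in $\mathcal A$.

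The coefficient of $\tau^\delta$ in (3) is therefore a symmetric Laurent polynomial of degree at most $\delta$, as is $N^\delta$. Since $\mathbb Q[[z,x]]=\mathbb Q[[\tau/x,x]]$, these two agree modulo $x^N$ after multiplication by $x^\delta$. Taking $N=\delta+1$ and using symmetry shows that they are equal. ∎

**Checks.** These are not used in the proofs.

1. Modulo $u^2$ and modulo $x^2$, formula (2) reduces to the two main theorems of [BM1].
2. At $x=1$, formula (3) gives $B_1=1-q-5q^2+\cdots$ and $B_2=1+5q+2q^2+\cdots$, as in [Gö].
3. For plane quartics, $BG_2=3x^{-1}+21+3x$, so $\widetilde{BG}_2=3-21x-18x^2+\cdots$. The formula for $AR_2$ gives the same three coefficients, although the degree is far below our bound.
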